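\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\e}{\varepsilon}
\newcommand{\wti}{\widetilde}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

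\title[Minimal hypersurfaces in prescribed homology classes]{Infinitely many minimal hypersurfaces in prescribed homology classes for arbitrary metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a compact Lie group $G$ act isometrically on a closed Riemannian manifold $M$, with all orbits of codimension at least three. We show that every nonzero $G$-homology class of locally $G$-boundary-type contains infinitely many $G$-invariant minimal hypersurfaces of optimal regularity. The metric is arbitrary and the dimension is not bounded above. The same argument extends Song's solution of Yau's conjecture to all dimensions. For trivial $G$ and $\dim M\in\{3,4\}$ we also treat the zero class.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivations}
By the min-max theory of Almgren, Pitts \cite{Pitts} and Schoen--Simon \cite{SS}, every closed Riemannian manifold $(M^{n+1},g)$, $n\geq 2$, contains a minimal hypersurface that is smoothly embedded outside a set of dimension at most $n-7$. Yau \cite{Yau} conjectured that a closed three-manifold contains infinitely many minimal surfaces. For $3\leq n+1\leq 7$, infinitude was proved by Marques--Neves \cite{MN} under the Frankel property, by Irie--Marques--Neves \cite{IMN} for generic metrics, and by Song \cite{Song} for all metrics. For $n+1\geq 8$ it was proved for generic metrics by Y.~Li \cite{Li}. To our knowledge, the case of arbitrary metrics has remained open in these dimensions.

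T.~Wang \cite{Wang} proposed to prescribe both a symmetry and a homology class. Let a compact Lie group $G$ act on $M$ by isometries; the prefix `$G$-' indicates invariance. A mod $2$ $G$-cycle $\Sigma_0$ of dimension $n$ and finite mass is of {\em locally $G$-boundary-type} if near each orbit it bounds a $G$-set. Its {\em $G$-homology class} is
\[ \alpha=\{\Sigma_0+\partial\Omega:\ \Omega \text{ is a $G$-invariant Caccioppoli set}\}. \]
In this paper a {\em class} always means a class of this type. For trivial $G$ the classes are the elements of $H_n(M;\mb Z_2)$.

\begin{conjecture}[cf.\ {\cite[Conjectures 1.2, 1.3]{Wang}}]\label{Conj}
For every $G$-invariant metric, each class contains infinitely many minimal $G$-hypersurfaces.
\end{conjecture}

The restriction on $\Sigma_0$ is needed. If $G$ is generated by a reflection of the round $S^3$, then every cycle $G$-homologous to the mirror contains the mirror. By Frankel's theorem, the mirror is the only embedded minimal one.

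Assuming $3\leq\codim(G\cdot x)\leq 7$ for all $x$, Wang \cite[Theorem 1.4]{Wang} proved the conjecture for $G$-bumpy metrics and for metrics with $\Ric>0$, by extending Zhou's multiplicity one theorem \cite{Zhou}. For other metrics higher multiplicity can occur \cite{WZ}, and a component of even multiplicity is invisible in homology. The closest result for general metrics is due to X.~Li and Wang \cite{LW}, under the same bounds on the codimension. They obtain infinitely many minimal $G$-hypersurfaces. They prove the conjecture when only finitely many $G$-connected minimal hypersurfaces lack a $G$-invariant unit normal, and they prove it for $\alpha\neq0$ when $\alpha$ is the only nonzero class.

\subsection{Main results}
We take $M$ closed and connected, and assume only that
\begin{equation}\label{Eq: codim}
\codim(G\cdot x)\geq 3\qquad\text{for all }x\in M.
\end{equation}
Minimal hypersurfaces are closed, of multiplicity one, possibly disconnected, and smoothly embedded outside a set of dimension at most $n-7$ (Definition \ref{Def: minimal}). If all orbits have codimension at most $7$, then the $G$-invariant ones are smooth, since the singular set is a union of orbits.

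\begin{theorem}\label{Thm: nonzero}
Assume \eqref{Eq: codim}. For every $G$-invariant metric, every nonzero class contains infinitely many minimal $G$-hypersurfaces.
\end{theorem}

\begin{theorem}\label{Thm: Yau}
Assume \eqref{Eq: codim}. For every $G$-invariant metric there are infinitely many $G$-connected minimal $G$-hypersurfaces. In particular, every closed Riemannian manifold of dimension at least $3$ contains infinitely many connected minimal hypersurfaces.
\end{theorem}

\begin{theorem}\label{Thm: zero}
If $n+1\in\{3,4\}$, then for every metric on $M$, every class in $H_n(M;\mb Z_2)$, including the zero class, contains infinitely many smooth closed embedded minimal hypersurfaces.
\end{theorem}

The first two results follow from a crossing theorem. We call a minimal $G$-hypersurface {\em maximal} if no minimal $G$-hypersurface is disjoint from it. A minimal $G$-hypersurface $\Sigma$ {\em crosses} a $G$-connected one $S$ if $\Sigma\cap S\neq\emptyset$ and $S$ is not a $G$-component of $\Sigma$.

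\begin{theorem}\label{Thm: crossing}
Assume \eqref{Eq: codim}, and let $\alpha$ be any class. For $i=1,\dots,q$, where $q\geq0$, let $S_i$ be a $G$-component of a maximal minimal $G$-hypersurface $F_i$. Then there is a minimal $G$-hypersurface $\Sigma$ that crosses every $S_i$, such that some (possibly empty) union of $G$-components of $\Sigma$ lies in $\alpha$.
\end{theorem}

\begin{remark}
We do not settle Conjecture \ref{Conj} for the zero class when $n+1\geq5$ or $G$ is nontrivial, and we do not obtain the area asymptotics that \cite{Wang} gives for $\Ric>0$. The zero class in dimension $4$ uses a result from the preprints \cite{FS,LLW}, stated in Section \ref{Subsec: proof zero}.
\end{remark}

\subsection{Traps for the Allen--Cahn flow}
The proofs in \cite{Song,LW} cut $M$ along minimal hypersurfaces with contracting neighborhoods and attach cylindrical ends, which requires smoothness. We keep $M$ intact and use these hypersurfaces as barriers for the Allen--Cahn flow. Once a one-sided collar of such a hypersurface has been almost empty for a long time, it contains an almost empty layer at all later times. The states of energy at most $L$ with such a layer have Krasnoselskii genus $O(L)$, while the whole sublevel set has genus at least $cL^3$. Comparing the two forces a critical point that crosses the barriers.

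The counting of widths follows Marques--Neves \cite{MN}, and the sweepouts are a variant of those of Gromov and Guth \cite{Guth}. The link between contracting neighborhoods and linear growth is Song's idea. Bounding disjoint families by homology appears in \cite{LW}, and the double cover is that of \cite{Wang}. The local change of metric is borrowed from \cite{IMN}. Allen--Cahn min-max was developed in \cite{Gua,GG}, and flows between its critical points were studied in \cite{CG}. Montezuma \cite{Mon} earlier obtained min-max hypersurfaces meeting a given mean-concave region.

\subsection{Outline}
Section \ref{Sec: prelim} lists the results we quote and sets up the Allen--Cahn theory in a class. Section \ref{Sec: traps} constructs traps and proves the linear bound. Theorems \ref{Thm: crossing}, \ref{Thm: nonzero} and \ref{Thm: Yau} are proved in Section \ref{Sec: crossing}, and Theorem \ref{Thm: zero} in Section \ref{Sec: zero}.

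\section{Preliminary}\label{Sec: prelim}

We assume \eqref{Eq: codim} throughout and fix $\Lambda>0$ with $\Ric\geq-\Lambda$. We write $d_K$ for the distance to a set $K$. A $G$-set is {\em $G$-connected} if $G$ permutes its components transitively, and a {\em $G$-component} is the $G$-orbit of a component. Varifolds have dimension $n$, and integral varifolds are identified with their weight measures.

\subsection{Notations for minimal hypersurfaces}

\begin{definition}\label{Def: minimal}
A {\em minimal hypersurface} is the support $\Sigma$ of a nonzero stationary integral varifold in $M$, such that $\dim\sing\Sigma\leq n-7$ and $\Sigma$ is stable in a neighborhood of each point. Here {\em stable in $O$} means
\begin{equation}\label{Eq: stable}
\int_\Sigma(|A|^2+\Ric(\nu,\nu))\psi^2\leq\int_\Sigma|\nabla\psi|^2\qquad\text{for all }\psi\in C^1_c(O\cap\reg\Sigma).
\end{equation}
\end{definition}

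We use Allard's compactness theorem and the following results.
\begin{itemize}
\item[(M1)] (\cite{SS}, see also \cite{BW}.) Let $\Sigma_j\subset O$ have bounded area and singular sets of dimension at most $n-7$. Suppose they are stable minimal for metrics $g_j\to g$, or are stable boundaries of prescribed mean curvature $h_j\to0$, with smooth convergence of the data. Then the support of any varifold limit is minimal and stable in $O$, its singular set has dimension at most $n-7$, and the convergence is smooth near its regular points. Moreover, a point of a minimal hypersurface with a planar tangent cone is regular. In particular, a point of $\Sigma$ nearest to a point outside $\Sigma$ is regular.
\item[(M2)] (\cite{Wic}.) A stationary integral varifold with stable regular part and $\mc H^{n-1}$-null singular set has singular set of dimension at most $n-7$.
\item[(M3)] (\cite{SW}.) If the support of a stationary varifold lies on one side of a smooth connected minimal hypersurface and touches it, then it contains it.
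\item[(M4)] (\cite{Ilm96}.) If the supports of two stationary integral varifolds meet in an $\mc H^{n-2}$-null set, then they are disjoint. A connected minimal hypersurface has connected regular part.
\end{itemize}
A minimal hypersurface has finitely many components, by the monotonicity formula. By (M4), a stationary varifold supported on it has constant multiplicity on each component.

\begin{lemma}\label{Lem: rank}
There is $b_0=b_0(M,G)$ such that, if a minimal $G$-hypersurface has $m$ $G$-components, then at least $2^{m-b_0}$ unions of them, counting the empty union, lie in the zero class.
\end{lemma}
\begin{proof}
The unions form a vector space $\mb Z_2^m$, which maps linearly to $H_n(M;\mb Z_2)$. An element of the kernel is a boundary $\partial\Omega$, and $G$ acts on the pair $\{\Omega,M\setminus\Omega\}$. This gives a linear map from the kernel to the finite group $\mathrm{Hom}(G/G^0,\mb Z_2)$. The kernel of the latter map lies in the zero class.
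\end{proof}

\subsection{Weakly minimal sets and Brakke flows}
Let $\tr_n$ denote the sum of the $n$ lowest eigenvalues. A relatively closed subset $K$ of an open set $O$ is {\em weakly minimal in $O$} if $\tr_n\nabla^2\psi(p)\leq0$ whenever $\psi$ is smooth and $\psi|_K$ has a local maximum at $p$. These are the $(n,0)$-sets of White \cite{W16}. Supports of stationary varifolds are weakly minimal. If $K$ is weakly minimal in $M$, then White's theorem on the distance to such a set \cite{W16} gives
\begin{equation}\label{Eq: distance}
\Delta d_K\leq\Lambda d_K\quad\text{on }M\setminus K
\end{equation}
in the viscosity sense, and hence in the sense of distributions.

For an integral Brakke flow $\mu_t$, let $\mc Z$ be the closure of $\bigcup_t\spt\mu_t\times\{t\}$, with time slices $Z(t)$. We denote the mean curvature vector by $\mathbf H$. The following facts are standard \cite{Bra,Ilm94,HW}; all times are later than the initial time.
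\begin{itemize}
\item[(B1)] There are $c,r_0>0$ such that $p\in Z(t)$ implies $\mu_{t-cr^2}(B_r(p))\geq cr^n$ for $r\leq r_0$.
\item[(B2)] If a smooth function $\psi$, restricted to $\mc Z\cap\{t\leq t_0\}$, has a local maximum at $(p,t_0)$, then $\partial_t\psi\geq\tr_n\nabla^2\psi$ there.
\item[(B3)] A splitting of $Z(t_0)$ into two disjoint compact sets extends to a splitting of $\mc Z\cap\{t\geq t_0\}$ into two disjoint closed sets, each carrying a Brakke flow. A flow that is disjoint from a smooth closed minimal hypersurface stays disjoint from it.
\end{itemize}
When $\nabla\psi\neq0$, we may replace $\tr_n$ by the trace over $(\nabla\psi)^\perp$, both in (B2) and for weakly minimal sets. To see this, use $e^{\lambda\psi}$ and let $\lambda\to\infty$.

\subsection{The Allen--Cahn energy in a prescribed class}
Fix a class $\alpha\ni\Sigma_0$. Cover $M$ by finitely many open $G$-sets $O_a$ carrying $G$-invariant BV functions $v_a:O_a\to\{\pm1\}$ with jump set $\Sigma_0\cap O_a$. We call a set {\em small} if it lies in some $O_a$. The products $v_av_b$ are locally constant and $G$-invariant. They are therefore the transition functions of a double cover $\wti M\to M$, possibly disconnected, and $G$ acts on $\wti M$ through the first factor of each $O_a\times\{\pm1\}$.

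The formula $\tilde v(x,s)=sv_a(x)$ defines a $G$-invariant function on $\wti M$ that is odd under the deck involution. If $v$ is another invariant odd BV function with values $\pm1$, then $v\tilde v$ descends to $M$. Hence the jump set of $v$ projects to a cycle in $\alpha$.

Let $\mc X$ be the Hilbert space of $G$-invariant odd functions in $W^{s,2}(\wti M)$, for a fixed large $s$. For $u\in\mc X$, $0<\e\leq1$ and $W(u)=(1-u^2)^2/4$, define on $M$
\[ \mu_\e(u)=\frac{3}{2\sqrt2}\Big(\frac\e2|\nabla u|^2+\frac{W(u)}\e\Big)\,d\!\Vol,\qquad E_\e(u)=\mu_\e(u)(M). \]
Morse indices are computed in $\mc X$. The odd function $\Psi(u)=\frac32\int_0^u|1-s^2|\,ds$ satisfies $\Psi(\pm1)=\pm1$ and
\begin{equation}\label{Eq: MM}
|\nabla\Psi(u)|\,d\!\Vol\leq C\mu_\e(u).
\end{equation}

Let $\Phi_t$ be the odd semiflow on $\mc X$ defined by $\partial_tu=\Delta u-\e^{-2}W'(u)$. We call its trajectories {\em solutions}. Along a solution $E_\e$ is nonincreasing, $|u|\leq2$ after unit time, and for smooth $\phi\geq0$,
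\begin{equation}\label{Eq: semidecreasing}
\frac d{dt}\int\phi\,d\mu_\e(u)\leq C(\phi)E_\e(u).
\end{equation}
By an {\em eternal flow} we mean a $G$-invariant integral Brakke flow on $M$ defined for all $t\in\mb R$. We apply on $\wti M$ the convergence theorem of Ilmanen, Soner and Tonegawa \cite{Ilm93,Soner,Ton}; see \cite{PP} and \cite[\S2.1]{CG} for the Riemannian setting.
\begin{itemize}
\item[(A)] Let $u_i$ be solutions with $\e_i\to0$ and energy at most $L$, defined on intervals exhausting $\mb R$. Along a subsequence, $\mu_{\e_i}(u_i(t))\to\mu_t$ for every $t$, where $\mu_t$ is an eternal flow of mass at most $L$.
\end{itemize}

Let $\mc V_k(g)$ be the set of $G$-invariant stationary integral varifolds $V$ such that
\begin{itemize}
\item $\spt V$ is empty or a minimal hypersurface;
\item the union of the components of odd multiplicity lies in $\alpha$;
\item among any $k+1$ disjoint small open $G$-sets, there is one in which $\spt V$ is stable.
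\end{itemize}

\begin{lemma}\label{Lem: compact}
{\rm(i)} If $u_i$ are critical points of $E_{\e_i}$, $\e_i\to0$, with bounded energy and index at most $k$, then a subsequence of $\mu_{\e_i}(u_i)$ converges to an element of $\mc V_k(g)$.

{\rm(ii)} If $g_i\to g$ smoothly are $G$-invariant metrics conformal to $g$, and $V_i\in\mc V_k(g_i)$ have bounded mass, then a subsequence converges to an element of $\mc V_k(g)$.
\end{lemma}
\begin{proof}
(i) By \cite{HT,Gua}, a subsequence converges to a stationary integral varifold $V$, whose multiplicity is odd exactly on the jump set of $\lim u_i$, up to a null set. So the mod $2$ reduction of $V$ lies in $\alpha$.

Given $k+1$ disjoint small open $G$-sets, $u_i$ is stable under invariant variations in one of them. It is then stable there under all variations. Indeed, the cover is equivariantly trivial over a small set, and replacing a test function $\psi$ by the square root of the $G$-average of $\psi^2$ does not increase the second variation. By \cite{TW,Gua}, in one of the given sets $\spt V$ is stable with singular set of dimension at most $n-7$.

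For each orbit $O$ there is thus $r>0$ such that this holds in all annuli $\{s<d_O<r\}$, $s>0$. Otherwise it would fail in $k+1$ disjoint small annuli. Since $\dim O\leq n-2$, a logarithmic cutoff extends \eqref{Eq: stable} across $O$, and (M2) applies.

(ii) The limit is stationary and integral. The mod $2$ reductions converge by \cite{W09}, and the limit cycle lies in $\alpha$ by BV compactness. The rest is as in (i), with (M1) in place of \cite{TW}.
\end{proof}

\begin{lemma}\label{Lem: sweepout}
There is $C_0$ such that for all $k\geq1$ and $\e\leq1$ there is an odd continuous map $\sigma:S^k\to\mc X$ with $E_\e\circ\sigma\leq C_0k^{1/3}$.
\end{lemma}
\begin{proof}
If all orbits in a closed $G$-manifold have dimension at most $D$, then each is covered by $Cr^{-D}$ balls of radius $r\leq1$, with $C$ independent of the orbit. This follows by induction on the dimension of the manifold. In a tube $G\times_KB$ given by the slice theorem, an orbit has the form $G\times_K(K\cdot v)$. The set $K\cdot v$ is a shrunken copy of an orbit in the unit sphere of the slice, of dimension at most $D-\dim G/K$.

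So \eqref{Eq: codim} gives $\Vol(B_s(O))\leq Cs^3$ for all orbits $O$ and $s\leq 1$. Since $\Delta d_O^2\leq C$ by Laplacian comparison, we get $\Per(B_s(O))\leq C\Vol(B_s(O))/s\leq Cs^2$.

Let $r=k^{-1/3}$, and let $O^1,O^2,\dots$ be a maximal $r$-separated family of orbits. The tubes $B_r(O^a)$ cover $M$ with bounded overlap, so their perimeters sum to at most $C/r$. Put $\varrho=a+d_{O^a}/r$ on $B_r(O^a)\setminus\bigcup_{b<a}B_r(O^b)$. For $p$ in the unit sphere $S^k$ of polynomials of degree at most $k$, let $v^p=\tilde v\sgn p(\varrho)$. This family is odd and continuous in $L^1$. Its total variation is at most $C(1+r^{-1}+kr^2)\leq Ck^{1/3}$.

Finally let $u=\sigma(p)=e^{\e^2\Delta}v^p$. The heat semigroup estimates give
\[ |u|\leq1,\qquad \e|\nabla u|\leq C,\qquad \int\big(|\nabla u|+\e^{-1}|u-v^p|\big)\leq C|Dv^p|(\wti M). \]
Since $W(u)\leq C|u-v^p|$, the energy bound follows.
\end{proof}

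\begin{lemma}\label{Lem: generic}
Fix $\e$. For a dense set of odd continuous maps $\sigma:S^k\to\mc X$, every solution $\Phi_t\sigma(x)$ converges as $t\to\infty$ to a critical point of index at most $k$.
\end{lemma}
\begin{proof}
Every solution converges to a critical point, as $W$ is analytic \cite{Sim}. At a critical point $u$ of index $m$, the operator $D\Phi_1(u)$ has $m$ eigenvalues greater than $1$, and the rest of its spectrum lies in $[0,1]$. The center-stable manifold theorem \cite{CHT} gives a $C^1$ submanifold $\mc W_u$ of codimension $m$ that contains every point whose trajectory stays in a certain neighborhood of $u$. Countably many such neighborhoods cover the critical points of index greater than $k$. So the solutions to be avoided start in countably many sets $\Phi_j^{-1}(\mc W_u)$, $j\in\mb N$.

By backward uniqueness for the adjoint equation, $D\Phi_j$ has dense range \cite[\S7.3]{Hen}. Hence $\Phi_j$ is transverse to $\mc W_u$, and these sets are $C^1$ submanifolds of codimension greater than $k$. Write each as a countable union of closed sets, and cover $S^k$ by finitely many closed caps without antipodal pairs. By general position, the odd maps that send a given cap off a given closed piece form an open dense set. Baire's theorem finishes the proof.
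\end{proof}

\section{Collars and traps}\label{Sec: traps}

\subsection{Existence of attracting collars}

\begin{lemma}\label{Lem: noncrossing}
Let $T$ be a minimal hypersurface and $O\supset T$ an open set. Let $V_j$ be integral varifolds in $O$ with bounded mass, $\|\delta V_j\|(O)\to0$ and $\spt V_j\cap T=\emptyset$. If $V_j\to V$, then $\spt V\setminus T$ has positive distance from $T$.
\end{lemma}
\begin{proof}
Let $B$ be a small ball about a regular point of $T$, which $T$ cuts into two halves. Split $V_j$ accordingly and pass to a subsequence. In $B$ we get $V=V^++V^-$, where $V^\pm$ are stationary, integral, and supported in the closed halves. If $\spt V^\pm$ meets $T\cap B$, then it contains it by (M3), and $V^\pm-|T|$ is again a stationary integral varifold in $B$. After finitely many subtractions the support misses $T\cap B$.

Thus $V'=V\llcorner(O\setminus T)$ is stationary outside $\sing T$, and $\spt V'\cap T\subset\sing T$. Since $V'(B_s)\leq Cs^n$ near $T$ and $\mc H^{n-1}(\sing T)=0$, a cutoff argument shows that $V'$ is stationary in $O$. By (M4), $\spt V'\cap T=\emptyset$.
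\end{proof}

\begin{lemma}\label{Lem: separation}
Let $K_0,K_1$ be disjoint nonempty $G$-sets that are weakly minimal in $M$. Then some minimal $G$-hypersurface $\Sigma$ meets every path from $K_0$ to $K_1$, and $\Sigma\setminus T$ is compact for every minimal hypersurface $T\subset K_0\cup K_1$.
\end{lemma}
\begin{proof}
Write $d_i=d_{K_i}$. Fix a smooth invariant function $h$ equal to $1$ near $K_0$ and to $-1$ near $K_1$. Given $\lambda\in(0,1)$, choose $\delta<\lambda/(2\Lambda)$ with $h=(-1)^i$ on $\{d_i<2\delta\}$. Minimize $\Per(\Omega)-\lambda\int_\Omega h$ among sets with $\{d_0<\delta\}\subset\Omega\subset\{d_1>\delta\}$. The union of two minimizers is a minimizer. So the minimizer $\Omega_\lambda$ of largest volume is unique, and hence $G$-invariant.

For almost every $s\in(\delta,2\delta)$, integrating \eqref{Eq: distance} over $D=\{d_0<s\}\setminus\Omega_\lambda$ gives
\[ \Per(\Omega_\lambda\cup D)\leq\Per(\Omega_\lambda)+\Lambda s\Vol(D). \]
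As $\Lambda s<\lambda$, minimality forces $\Vol(D)=0$. In the same way $\Omega_\lambda$ misses $\{d_1<2\delta\}$. Thus $\partial\Omega_\lambda$ does not touch the obstacles. By the regularity theory for minimizers, it is a stable boundary of prescribed mean curvature $\lambda h$ with singular set of dimension at most $n-7$. Comparison with a fixed set bounds its area.

Let $\lambda\to0$. By (M1) the support $\Sigma$ of a limit is a minimal $G$-hypersurface. The supports converge in the Hausdorff sense, so $\Sigma$ meets every path from $K_0$ to $K_1$. The last assertion is Lemma \ref{Lem: noncrossing}.
\end{proof}

\begin{definition}
A {\em collar} of a minimal $G$-hypersurface $T$ is a $G$-invariant union $U$ of components of $\{0<d_T<2r\}$, for some $r>0$, with $\overline U\cap T\neq\emptyset$. We write
\[ d=d_T|_U,\qquad U_s=\{d<s\},\qquad T_s=\{d=s\}. \]
A set {\em avoids} the collar if it misses $U_s$ for some $s>0$, and a varifold does so if its support does. The collar is {\em attracting} if no nonempty $G$-set that is weakly minimal in $U$ lies in $\{d\leq r\}$.
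\end{definition}

An attracting collar remains attracting when $r$ is decreased.

\begin{proposition}\label{Prop: collar}
Let $S$ be a $G$-component of a maximal minimal $G$-hypersurface $F\neq S$. Then $S$ or $F\setminus S$ has an attracting collar that is avoided by every minimal $G$-hypersurface not crossing $S$.
\end{proposition}
\begin{proof}
Let $S'=F\setminus S$, and let $N$ be a $G$-component of $M\setminus F$ whose closure meets both $S$ and $S'$. Let $\mc K$ be the family of nonempty $G$-sets that are weakly minimal in $N$.

We claim that there are no $K,K'\in\mc K$ for which $S\cup K$ and $S'\cup K'$ have disjoint closures. If there were, these two sets would be compact and weakly minimal in $M$. Since $N$ contains a path from $K$ to $K'$, the hypersurface $\Sigma$ of Lemma \ref{Lem: separation} would meet $N$. Then $\Sigma\setminus F$ would be a minimal $G$-hypersurface disjoint from $F$, contrary to maximality.

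If the collar $N\cap\{d_S<2r\}$ is attracting for some small $r$, we are done, because a hypersurface not crossing $S$ avoids every collar of $S$. Otherwise $\mc K$ has members in arbitrarily small neighborhoods of $S$. By the claim, no member of $\mc K$ then has positive distance from $S$. Hence $N\cap\{d_{S'}<2r\}$ is attracting for small $r$, and a minimal $G$-hypersurface not crossing $S$ misses $N$ entirely.
\end{proof}

\subsection{Traps for Brakke flows}
Fix a mass bound $L$. Given a collar, we call an eternal flow {\em confined} if $Z(t)$ avoids the collar for each $t$.

\begin{definition}
A collar is a {\em trap} (for the bound $L$) if
\begin{itemize}
\item[(T1)] no nonzero stationary integral $G$-varifold is supported in a compact subset of $\{d\leq r\}$;
\item[(T2)] an eternal flow of mass at most $L$ is confined whenever, for some $s\in(0,r]$ and some $t_0$, we have $Z(t)\cap T_s=\emptyset$ for all $t\leq t_0$.
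\end{itemize}
\end{definition}

\begin{lemma}\label{Lem: attracting}
An attracting collar is a trap for every $L$.
\end{lemma}
\begin{proof}
(T1) is immediate. For (T2), let $s(t)=s$ for $t\leq t_0$ and $s(t)=se^{-(\Lambda+1)(t-t_0)}$ for $t\geq t_0$.

We first show that if $Z(t)$ misses $T_{s(t)}$ for all $t\leq t_1$, then it misses $U_{s(t)}$ for all $t\leq t_1$. The set $\mc Y=\{(x,t)\in\mc Z:t\leq t_1,\ x\in U_{s(t)}\}$ is open and closed in $\mc Z\cap(U\times(-\infty,t_1])$. Let $K$ be the closure in $U$ of its projection. Since the collar is attracting, it suffices to show that $K$ is weakly minimal in $U$.

If it is not, there are a closed ball $B\subset U$ and a function $\psi$ with $\tr_n\nabla^2\psi>c>0$ on $B$, such that $\psi|_{K\cap B}$ has a strict maximum at the center. For small $\lambda\in(0,c)$, the function $\psi+\lambda t$ attains its maximum over $\mc Y\cap(B\times\mb R)$, and does so over the interior of $B$. Then (B2) gives $\lambda>c$, a contradiction.

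Now suppose there is a first time $t^*>t_0$ with a point $p\in Z(t^*)\cap T_{s(t^*)}$. By the above and (B1), $d\geq s(t)$ on $Z(t)\cap U$ for all $t\leq t^*$. A point of $T$ nearest to $p$ is regular by (M1). Bend $T$ there slightly away from $p$, and let $\tilde d$ be the distance to the bent piece. Near $p$ this function is smooth, with $|\nabla\tilde d|=1$ and $\tilde d\geq d$, and equality holds at $p$. If the bending is small, the Riccati inequality gives $\Delta\tilde d(p)<(\Lambda+1)s(t^*)$. But (B2) applied to $s(t)-\tilde d$ gives the opposite inequality. So $t^*$ does not exist, and the flow is confined.
\end{proof}

\begin{lemma}\label{Lem: gap}
For each trap there are $\theta>0$ and a smooth function $\phi\geq0$ such that $f(\mu):=\int\phi\,d\mu$ has the following properties, for varifolds and flows of mass at most $L$.
\begin{itemize}
\item[(i)] If a stationary integral $G$-varifold $V$ avoids the collar, then $f(V)=0$.
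\item[(ii)] An eternal flow with $f(\mu_t)\leq\theta$ for all sufficiently negative $t$ is confined.
\item[(iii)] For each $\theta'>0$ there is $\kappa(\theta')>0$ such that a confined flow with $f(\mu_t)\geq\theta'$ satisfies $\mu_{t-1}(M)-\mu_t(M)\geq\kappa(\theta')$.
\end{itemize}
\end{lemma}
\begin{proof}
We claim that there is $\delta\in(0,r)$ such that every $V$ as in (i) misses $U_\delta$. Otherwise there are such varifolds $V_j$ with $0<s_j:=\min_{\spt V_j\cap U}d\to0$. Each $V_j\llcorner U$ is stationary in $\{d_T<2r\}$. By (T1) its support meets $T_s$ for every $s\in[s_j,r]$. So the support of a limit meets $T_s$ for every $s\in(0,r]$, contrary to Lemma \ref{Lem: noncrossing}.

Take $\phi$ with compact support in $U_\delta$ and $\phi=1$ on $\{\delta/4\leq d\leq3\delta/4\}$. This gives (i). If $\theta$ is small, then by (B1) a flow as in (ii) misses $T_{\delta/2}$ at all sufficiently negative times. So (ii) follows from (T2).

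If (iii) fails, there are confined flows $\mu^j$ with $f(\mu^j_0)\geq\theta'$ and $\int_{-1}^0\int|\mathbf H|^2\,d\mu_t^j\,dt\to0$. Choose $t_j\in(-1,0)$ such that $V_j=\mu^j_{t_j}$ is integral and $\|\delta V_j\|(M)\to0$. A subsequence converges to a stationary integral $G$-varifold $V$. Brakke's inequality gives $f(\mu_0^j)\leq f(V_j)+o(1)$, so $f(V)\geq\theta'$. But $V$ avoids the collar, by Lemma \ref{Lem: noncrossing} applied to $V_j\llcorner U$. This contradicts (i).
\end{proof}

\subsection{Persistence and the linear bound}
Fix a trap, and write $f(u)=f(\mu_\e(u))$. The convergence in (A) only controls bounded time intervals. The next result passes to arbitrarily long ones.

\begin{proposition}\label{Prop: persistence}
Let $u_i$ be solutions on $[0,\infty)$ with $\e_i\to0$ and energy at most $L$. Suppose that $f(u_i(t))\leq\theta$ on $[0,\tau_i]$, where $\tau_i\to\infty$. Then for any $t_i\geq\tau_i$, every limit flow of $u_i(t_i+\cdot)$ is confined.
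\end{proposition}
\begin{proof}
Write $f_i(t)=f(u_i(t))$. We start from a subsequence that gives the limit flow in question, and pass to further subsequences freely. Call a sequence $s_i\leq t_i$ {\em quiet} if, for each $\tau$, we have $f_i\leq\theta$ on $[s_i-\tau,s_i]$ for large $i$. The sequence $\tau_i$ is quiet. By Lemma \ref{Lem: gap}(ii), a limit flow centered within bounded distance of a quiet sequence is confined.

Given a quiet sequence $s_i$, let $s_i'$ be the largest number in $[s_i,t_i]$ with $f_i\leq\theta$ on $[s_i,s_i']$. This sequence is also quiet. If $t_i-s_i'$ has a bounded subsequence, we are done.

Otherwise $f_i(s_i')=\theta$, and a limit flow $\mu$ centered at $s_i'$ is confined with $f(\mu_0)=\theta$. By Lemma \ref{Lem: gap}(iii), $u_i$ loses energy at least $\kappa(\theta)/2$ on $[s_i'-1,s_i']$ for large $i$. Since $\mu$ loses only a finite amount of mass, the same lemma gives $f(\mu_t)\to0$ as $t\to\infty$. By \eqref{Eq: semidecreasing}, $f_i'$ is uniformly bounded above. Hence there is $\tau_0$ such that, for each $\tau>\tau_0$, we have $f_i\leq\theta$ on $[s_i'+\tau_0,s_i'+\tau]$ for large $i$. A diagonal argument gives a quiet sequence $s_i''\leq t_i$ with $s_i''-s_i'\to\infty$.

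Repeat the argument with $s_i''$. Each round uses energy at least $\kappa(\theta)/2$ on a new time interval, so the process stops after finitely many rounds.
\end{proof}

Since $\sing T$ does not disconnect a ball, $\overline U$ contains a regular point of $T$. So there is a closed $n$-disc $P\subset\reg T$ one side of which lies in $U$. Fix any such disc.

\begin{proposition}\label{Prop: linear}
There are $\tau,\e_0>0$ and an odd continuous map $Y:\mc X\to\mb R^J$, where $J\leq1+CL/\Area(P)$ and $C$ is universal, with the following property. If $\e<\e_0$ and a solution of energy at most $L$ has $f(u(t))\leq\theta$ on an interval $[t_0,t_0+\tau]$, then $Y(u(t))\neq0$ for all $t\geq t_0+\tau$.
\end{proposition}
\begin{proof}
Use Fermi coordinates $P\times(0,r_1]\subset U$, with $r_1$ so small that the metric is close to the product metric, and lift this set to $\wti M$. For $m\geq1$ let $a_m(u)$ be the average of $\Psi(u)$ over $Q_m=P\times[2^{-m}r_1,2^{1-m}r_1]$ in the product measure. Put
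\[ y_m=\sgn(a_m)\,(|a_m|-\tfrac12)_+. \]
If $E_\e(u)\leq L$, then \eqref{Eq: MM} gives $\sum_m|a_{m+1}-a_m|\leq CL/\Area(P)$. So the nonzero terms of $(y_m)$ change sign fewer than $J:=1+\lfloor CL/\Area(P)\rfloor$ times. Define
\[ Y^I(u)=\Big(\sum_{m=1}^Im^jy_m(u)\Big)_{j=0}^{J-1}. \]
Some polynomial of degree less than $J$ has the sign of $y_m$ at each $m$ with $y_m\neq0$. Hence $Y^I(u)=0$ only if $y_1=\dots=y_I=0$.

Suppose that the choice $Y=Y^i$, $\tau=i$, $\e_0=1/i$ fails for every $i$. We obtain $u_i$ and $t_i$ as in Proposition \ref{Prop: persistence}, with $|a_m(u_i(t_i))|\leq\frac12$ for $m\leq i$. A limit flow centered at $t_i$ is confined, so for some fixed $m$ the energy of $u_i(t_i)$ in $Q_m$ tends to $0$. Then $|u_i(t_i)|\to1$ in measure on $Q_m$. By \eqref{Eq: MM} and the Poincar\'e inequality, $|a_m(u_i(t_i))|\to1$, a contradiction.
\end{proof}

\section{The crossing theorem and its applications}\label{Sec: crossing}

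For a closed symmetric set $X\subset S^k$, the {\em genus} $\gamma(X)$ is the least $m$ for which there is an odd continuous map $X\to\mb R^m\setminus\{0\}$. Recall that $\gamma(S^k)=k+1$, and that the zero set of an odd continuous map $X\to\mb R^J$ has genus at least $\gamma(X)-J$.

\subsection{Proof of Theorem \ref{Thm: crossing}}\label{Subsec: crossing}
Suppose the theorem fails. Fix a large $k$, let $L=4C_0k^{1/3}$, and put
\[ \mc E=\big(\{0\}\cup\{m\Area(S_i):m\in\mb N,\ 1\leq i\leq q\}\big)\cap[0,L]. \]
For each $i$ with $F_i\neq S_i$, let $U^i$ be the collar given by Proposition \ref{Prop: collar}. Fix a disc $P_i$ for it, independent of $k$.

The support of a nonzero $V\in\mc V_k(g)$ fails to cross some $S_i$. If $F_i=S_i$, then maximality shows that $V$ is a multiple of $|S_i|$. Hence every $V\in\mc V_k(g)$ of mass at most $L$ satisfies
\begin{equation}\label{Eq: dichotomy}
V(M)\in\mc E,\qquad\text{or}\qquad V\text{ avoids one of the collars }U^i.
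\end{equation}

\medskip
{\bf Step 1:} {\it Perturb the metric while keeping \eqref{Eq: dichotomy}.}
Choose a smooth invariant function $0\leq\chi\leq1$ that is supported away from $\bigcup F_i$ and equals $1$ on a small ball $B$. Let $g_\eta=(1+\eta\chi)g$. Shrink the collars so that their $2r$-neighborhoods of $T$ stay away from $\spt\chi$. They are then attracting for $g_\eta$ as well.

We claim that, for small $\eta>0$, \eqref{Eq: dichotomy} holds for all $V\in\mc V_k(g_\eta)$ of mass at most $L$. Otherwise take counterexamples $V_j$ with $\eta_j\to0$. By Lemma \ref{Lem: compact}(ii) we may assume $V_j\to V\in\mc V_k(g)$, and the supports converge in the Hausdorff sense.

If $\spt V\subset\bigcup S_i$, then for large $j$ the support of $V_j$ misses $\spt\chi$. So $V_j\in\mc V_k(g)$, and it satisfies \eqref{Eq: dichotomy}. Otherwise $V$ avoids some $U=U^i$. Then for some $s\leq r$ and large $j$, the support of $V_j$ misses $T_s$. So $\spt V_j\cap U_s$ is weakly minimal in $U$, and hence empty. Both cases give a contradiction.

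\medskip
{\bf Step 2:} {\it Each value in $\mc E$ is taken by at most one width.}
For $1\leq j\leq k+1$ define
\[ c_j(g,\e)=\inf\Big\{\max_XE_\e\circ\sigma:\ \sigma:S^k\to\mc X\text{ odd and continuous},\ X\subset S^k,\ \gamma(X)\geq j\Big\}. \]
Lift $B$ to a ball $\wti B\subset\wti M$. There is $\beta>0$, independent of $\e$, such that $\int_{\wti B}u=0$ implies $\mu_\e(u)(B)\geq\beta$. Indeed, by \eqref{Eq: MM}, a sequence whose energy in $B$ tends to zero subconverges to $1$ or to $-1$ in $L^1(\wti B)$. Since $n\geq2$, for $\eta\leq1$ we have
\[ E^g_\e(u)+\tfrac\eta3\mu^g_\e(u)(B)\leq E^{g_\eta}_\e(u)\leq(1+\eta)^{\frac{n+1}2}E^g_\e(u). \]
Imposing $\int_{\wti B}\sigma(x)=0$ lowers the genus by at most one. Therefore
\begin{equation}\label{Eq: widths}
c_j(g,\e)\leq c_j(g_\eta,\e)\leq(1+\eta)^{\frac{n+1}2}c_j(g,\e),\qquad c_{j+1}(g_\eta,\e)\geq c_j(g,\e)+\tfrac{\eta\beta}3.
\end{equation}

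Choose a sequence $\e\to0$ along which $c_j(g,\e)\to\omega_j$ for all $j$. Fix $\eta>0$ so small that Step 1 applies, $(1+\eta)^{(n+1)/2}\leq2$, and no interval $(\omega_j,(1+\eta)^{(n+1)/2}\omega_j]$ meets $\mc E$. Along a subsequence, $c_j(g_\eta,\e)\to\omega_j'$, and $\omega_1'\leq\dots\leq\omega_{k+1}'\leq L/2$ by Lemma \ref{Lem: sweepout}. If $j\leq k$ and $\omega_j'\in\mc E$, then \eqref{Eq: widths} gives $\omega_j'=\omega_j<\omega_{j+1}'$.

\medskip
{\bf Step 3:} {\it Few widths lie between consecutive values in $\mc E$.}
We now work with $g_\eta$. By Lemma \ref{Lem: attracting} each $U^i$ is a trap. Let $f_i,\theta_i$ and $Y_i$ be given by Lemma \ref{Lem: gap} and Proposition \ref{Prop: linear}, with a common $\tau$. Together the $Y_i$ form an odd map $Y:\mc X\to\mb R^J$, where $J\leq C(1+L)$ and $C$ is independent of $k$.

We claim that each component of $[0,L]\setminus\mc E$ contains $\omega'_j$ for at most $J$ indices $j$. Otherwise $a<\omega_j'\leq\omega_{j+J}'<b$ for some $j$ and some interval $[a,b]\subset[0,L]\setminus\mc E$. Take $\e$ small in our sequence. By Lemma \ref{Lem: compact}(i), Step 1 and Lemma \ref{Lem: gap}(i), every critical point with index at most $k$ and energy in $[a,b]$ satisfies $f_i<\theta_i$ for some $i$.

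Choose $\sigma$ as in Lemma \ref{Lem: generic} and $X$ with $\gamma(X)\geq j+J$, such that $E_\e\circ\sigma<b$ on $X$. For each $x\in X$, the solution $\Phi_t\sigma(x)$ either reaches energy less than $a$, or satisfies $f_i<\theta_i$ for some $i$ on a closed time interval of length $\tau$. Both conditions are open in $x$. By compactness and Proposition \ref{Prop: linear}, there is $t^*$ such that for all $x\in X$,
\begin{equation}\label{Eq: cover}
E_\e(\Phi_{t^*}\sigma(x))<a\qquad\text{or}\qquad Y(\Phi_{t^*}\sigma(x))\neq0.
\end{equation}
The zero set of $Y\circ\Phi_{t^*}\circ\sigma$ in $X$ has genus at least $j$. Hence $c_j(g_\eta,\e)<a$ for all small $\e$ in the sequence, which contradicts $\omega_j'>a$.

\medskip
Steps 2 and 3 give
\[ k+1\leq(1+J)\,\#\mc E\leq C(1+L)^2\leq Ck^{2/3}, \]
with $C$ independent of $k$. This is false for large $k$. \qed

\subsection{Application to infinite existence}

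\begin{proof}[Proof of Theorem \ref{Thm: nonzero}]
Suppose $R_1,\dots,R_q$ are all the minimal $G$-hypersurfaces in $\alpha\neq0$. If $R_i$ is a union of $G$-components of a minimal $G$-hypersurface with $m$ $G$-components, then $2^{m-b_0}\leq q$ by Lemma \ref{Lem: rank}. Taking $m$ as large as possible, we extend $R_i$ to a maximal $F_i$.

Choose a $G$-component $S_i$ of each $R_i$, and let $\Sigma$ be given by Theorem \ref{Thm: crossing}. Some union of its $G$-components lies in $\alpha$. This union is nonempty because $\alpha\neq0$, so it equals some $R_i$. Then $\Sigma$ does not cross $S_i$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm: Yau}]
Suppose $S_1,\dots,S_q$ are all the $G$-connected minimal $G$-hypersurfaces. Each of them extends to a maximal one. Theorem \ref{Thm: crossing} with $\alpha=0$ gives $\Sigma$ crossing all of them. This is impossible, since a $G$-component of $\Sigma$ is on the list.
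\end{proof}

\section{The zero class in dimensions three and four}\label{Sec: zero}

In this section $G$ is trivial, $n\in\{2,3\}$ and $\alpha=0$. The new difficulty is that all components of a limit varifold may have even multiplicity. Such components are stable, and we show that each of them has a trap.

\subsection{Ancient flows near a degenerate hypersurface}
The next lemma rules out necks. Its first step is a parabolic analogue of Almgren's height bound for stationary varifolds.

\begin{lemma}\label{Lem: no neck}
Let $\Gamma=\{z=0\}$ be a closed hypersurface in a metric $N^2dz^2+g_z$, and suppose the level sets of $z$ have mean curvature $O(|z|^3)$. For each $L$ there is $h_0>0$ with the following property. If $\mu_t$, $t\leq0$, is an integral Brakke flow of mass at most $L$ supported in $\{|z|\leq h_0\}$, then $Z(t)\setminus\Gamma$ is compact for all sufficiently negative $t$.
\end{lemma}
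\begin{proof}
Constants may depend on $L$ and the metric. For any flow in this region let $h(t)=\max_{Z(t)}|z|$. By (B2) there is $c_1>0$ such that, for $0<a\leq h_0$,
\begin{equation}\label{Eq: barrier}
h(t)\leq a\quad\Longrightarrow\quad h\leq2a\ \text{ on }[t,t+c_1a^{-2}].
\end{equation}

{\bf Step 1:} {\it Suppose $h\leq2h_*$ on $I=[t^*-c_1h_*^{-2},t^*]$, where $0<h_*\leq h_0$. Then $Z(t')$ misses $\{|z|=a\}$ for some $a\in(h_*/8,h_*/4)$ and some $t'\in I$ with $t'\leq t^*-1$.}

For a hyperplane $\Pi$, let $\vartheta$ be the length of the projection of $\partial_z/N$ to $\Pi$. The Lie derivative of the metric along $\partial_z$ has no mixed terms. Hence $\Div_\Pi\partial_z=O(|z|^3+\vartheta^2)$, and
\[ \Div_\Pi(z\partial_z)=\vartheta^2+O(z^4+|z|\vartheta^2). \]
Let $\zeta(x,z)=\int_0^zsN^2(x,s)\,ds$, which is comparable to $z^2$. Then $\nabla\zeta=z\partial_z+\xi$ with $\xi\perp\partial_z$ and $|\xi|\leq Cz^2$. As $\mathbf H$ is normal \cite{Bra}, we have $|\langle\xi,\mathbf H\rangle|\leq Cz^2\vartheta|\mathbf H|\leq\zeta|\mathbf H|^2+Cz^2\vartheta^2$. For small $h_0$, Brakke's inequality gives
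\[ \frac d{dt}\int\zeta\,d\mu_t\leq\int\big(-\tfrac12\vartheta^2+Cz^4\big)\,d\mu_t. \]
Thus $\int_I\int\vartheta^2\,d\mu_t\,dt\leq Ch_*^2$. By the Hardy--Littlewood maximal inequality there is $t'$ with $[t'-1,t'+1]\subset I$ such that
\begin{equation}\label{Eq: tilt}
\int_{t'-s}^{t'}\int\vartheta^2\,d\mu_t\,dt\leq Ch_*^4s\qquad\text{for }0<s\leq1.
\end{equation}

Let $p\in Z(t')$, and put $\lambda=h_*/Q$ for a large constant $Q$. Let $\beta=\beta_0((z-z(p))/\lambda)$, where $\beta_0$ is a cutoff supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$. Then
\[ |\tr_\Pi\nabla^2\beta|\leq C(\vartheta^2/\lambda^2+\vartheta/\lambda+h_*^3/\lambda). \]
Embed the region isometrically in a Euclidean space, and let $\rho$ be the $n$-dimensional backward heat kernel centered at $(p,t')$. Huisken's monotonicity formula and its weighted form \cite{Eck} give, on $[t'-1,t')$,
\[ \int\rho\,d\mu_t\leq C,\qquad \frac d{dt}\int\beta\rho\,d\mu_t\leq\int(C\beta-\tr_\Pi\nabla^2\beta)\rho\,d\mu_t. \]
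By (B1), $\int\beta\rho\,d\mu_{t'-s_*}\geq c$ for some $s_*$ comparable to $\lambda^2$. Since $n\leq3$, we have $\rho\leq C(t'-t)^{-3/2}$. Summing \eqref{Eq: tilt} over dyadic intervals gives
\[ \mathsf e:=\lambda^{-2}\int_{t'-1}^{t'-s_*}\int\vartheta^2\rho\,d\mu_t\,dt\leq Ch_*^4\lambda^{-3}=CQ^3h_*. \]
Integrating the weighted formula and using the Cauchy--Schwarz inequality, we get
\[ \mu_{t'-1}(\{|z-z(p)|<\lambda\})\geq c-C(\mathsf e+\mathsf e^{1/2}+Qh_*^2)\geq c/2. \]
Here $c$ is independent of $Q$, and $h_0$ is small depending on $Q$. If $Z(t')$ met $\{|z|=a\}$ for every $a\in(h_*/8,h_*/4)$, there would be at least $Q/16-1$ disjoint slabs of this kind. For large $Q$ this contradicts the mass bound.

\medskip
Suppose in addition that $h(t^*)=h_*$. By (B3), the flow splits after time $t'$ into an inner and an outer part, and the outer part stays disjoint from $\Gamma$. By \eqref{Eq: barrier} the inner part has height less than $h_*$ at time $t^*$. So the outer part survives until $t^*$. By (B1) it has mass at least a fixed $c_2>0$ at some time in $(t',t^*)$.

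\medskip
{\bf Step 2:} {\it Conclusion.}
Let $t_1$ be any time before which $\mu$ loses mass less than $c_2$. For $s\leq t_1-1$, let $\mc B_s$ be the Boolean algebra formed by the time-$t_1$ slices of the open and closed subsets of $\mc Z\cap\{s\leq t\leq t_1\}$. It is finite, by (B1) and the mass bound. It decreases as $s\to-\infty$, so it is constant for $s\leq s_0$, say. It suffices to show that no atom $K$ of $\mc B_{s_0}$ meets both $\Gamma$ and its complement.

Suppose $K$ does. For $s<s_0$, restrict the flow to an open and closed subset of $\mc Z\cap\{s\leq t\leq t_1\}$ with final slice $K$, and let $h$ refer to this restriction. By \eqref{Eq: barrier}, $h(s_0)\geq h_1$ for some $h_1>0$ independent of $s$. Take $s<s_0-2c_1h_1^{-2}$.

Start with $t^*=s_0$. Whenever $h>2h(t^*)$ somewhere on $[t^*-c_1h(t^*)^{-2},t^*]$, move $t^*$ to such a time. The lengths of these intervals sum to less than $2c_1h_1^{-2}$, and the process stops because $h\leq h_0$. Step 1 now applies with $h_*=h(t^*)$, and splits off an outer part at a time $t'\leq s_0$. By the choice of $t_1$, this part survives until $t_1$. Its final slice is a nonempty subset of $K\setminus\Gamma$ belonging to $\mc B_{t'}=\mc B_{s_0}$. So $K$ is not an atom, a contradiction.
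\end{proof}

\subsection{Proof of Theorem \ref{Thm: zero}}\label{Subsec: proof zero}
By Theorem \ref{Thm: nonzero}, only the zero class remains. Suppose it contains only finitely many minimal hypersurfaces $R_1,\dots,R_q$. By Lemma \ref{Lem: rank}, there is $\ell$ such that every minimal hypersurface has at most $\ell$ components. Choose a component $S_i$ of each $R_i$, and extend $R_i$ to a maximal $F_i$.

We call a connected minimal hypersurface $\Gamma$ {\em stable} if \eqref{Eq: stable} holds with $O=M$. Equivalently, its two-sided cover $\hat\Gamma$ is stable, where $\hat\Gamma=\Gamma$ if $\Gamma$ is two-sided.

\begin{lemma}\label{Lem: stable traps}
Under this finiteness assumption, for each $L$ the set $\mc S_L$ of connected stable minimal hypersurfaces of area at most $L$ is finite. Each of them has a collar that is a trap for $L$. It remains a trap if the metric is changed outside $\{d_\Gamma\leq 2r\}$.
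\end{lemma}
\begin{proof}
A stable $\Gamma$ is not a smooth limit of other minimal hypersurfaces $\Gamma_j$ that lift to graphs over $\hat\Gamma$. Indeed, the normalized graph functions would converge to a nonzero Jacobi field, which has no zeros by stability. So $\Gamma_j$ would be disjoint from $\Gamma$. Then $\Gamma_j\cup\Gamma$ (if $\Gamma$ is two-sided) or $\Gamma_j$ (if it is one-sided) would be null-homologous for all large $j$, contrary to the assumption. Together with (M1), this shows that $\mc S_L$ is finite.

Let $\varphi>0$ be the first Jacobi eigenfunction of $\hat\Gamma$. As in \cite{Song}, the implicit function theorem foliates a neighborhood of $\hat\Gamma$ by level sets of a function $z$ with
\[ \Div(\nabla z/|\nabla z|)=c(z)\varphi,\qquad c(0)=0,\qquad c'(0)\geq0. \]
In the one-sided case the deck involution reverses $z$. By the first paragraph, $c(z)\neq0$ for small $z\neq0$.

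If $zc(z)>0$ on one side, then $|z|$ has no local maximum on a weakly minimal subset of that side. So the collar on that side is attracting, and Lemma \ref{Lem: attracting} applies.

Otherwise $zc(z)<0$ on both sides. This forces $c'(0)=c''(0)=0$, so $c(z)=O(|z|^3)$. Take $U=\{0<d_\Gamma<2r\}$ with $r$ small. Property (T1) follows by considering the minimum of $|z|$ on the support. For (T2), the part of the flow in $\{d_\Gamma<s\}$ is a Brakke flow for $t\leq t_0$. Lift it to the neighborhood of $\hat\Gamma$ and apply Lemma \ref{Lem: no neck} with the bound $2L$. We find that $Z(t)\setminus\Gamma$ is compact for all sufficiently negative $t$. From then on, the part lying in $\Gamma$ stays in $\Gamma$ by \eqref{Eq: barrier}, and the rest stays disjoint from $\Gamma$ by (B3). So the flow is confined.
\end{proof}

Let $\mc V_k'(g)$ consist of those $V\in\mc V_k(g)$ whose components of multiplicity at least two are stable. We check that Lemma \ref{Lem: compact} holds for $\mc V_k'$.

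For (i), we use the following theorem. In a limit of Allen--Cahn critical points with bounded energy and index, a component of multiplicity at least two carries a positive Jacobi field on its two-sided cover. This is \cite[Theorem 4.1]{CM} for $n=2$. For $n=3$, see \cite{FS} and \cite{LLW}.

For (ii), we argue as in \cite{Sharp}. By (M1), a subsequence of the supports converges smoothly away from at most $k$ points. Let $\Gamma$ have multiplicity at least two in the limit. If only one sheet converges to $\Gamma$, then this sheet has multiplicity at least two, so it and $\Gamma$ are stable. If there are several, the normalized distance between the outermost sheets converges to a positive solution of the Jacobi equation off finitely many points. This again implies stability.

Now we repeat Section \ref{Subsec: crossing} with $\mc V_k'$ in place of $\mc V_k$. Let $V\in\mc V_k'(g)$ have mass at most $L$. If its odd part is nonempty, then that part is some $R_i$, so $\spt V$ does not cross $S_i$. Hence $V$ satisfies \eqref{Eq: dichotomy} or
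\begin{equation}\label{Eq: third}
V\neq0\text{ and all components of }\spt V\text{ belong to }\mc S_L.
\end{equation}
Choose $\chi$ to vanish also near the members of $\mc S_L$, and shrink the collars accordingly. Step 1 then shows that these alternatives persist for $g_\eta$, because a limit satisfying \eqref{Eq: third} misses $\spt\chi$. Step 2 is unchanged. In Step 3 we have no bound on $\#\mc S_L$, so the new traps must be combined more carefully.

For $\Gamma\in\mc S_L$ take the data $f_\Gamma,\theta_\Gamma,Y_\Gamma$ of its trap, using a disc of at least half the area of $\Gamma$. Areas of minimal hypersurfaces are bounded below. So we may take $Y_\Gamma:\mc X\to\mb R^{J'}$ with $J'\leq C(1+L)$, where $C$ is independent of $\Gamma$ and $k$.

We run Step 3 with $J+\ell J'$ in place of $J$. Let $a,b,\sigma,X$ be as there. For $x\in X$ whose limiting critical point $u_x$ has energy at least $a$, choose $V_x=V_{-x}$ nearest to $\mu_\e(u_x)$ among the elements of $\mc V_k'(g_\eta)$ with mass in $[a,b]$. Here we use any metric for weak convergence; the distance tends to zero uniformly as $\e\to0$. Define
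\begin{align*}
X_\Gamma&=\{x\in X:\ \Gamma\text{ is a component of }\spt V_x\},\\
O_\Gamma&=\{x\in X:\ f_\Gamma(\Phi_t\sigma(x))<\theta_\Gamma\text{ on some closed time interval of length }\tau\}.
\end{align*}
The set $O_\Gamma$ is open, and it contains $X_\Gamma$ for small $\e$ by Lemma \ref{Lem: gap}(i).

If $\Gamma'\in\mc S_L$ crosses $\Gamma$, then $O_\Gamma\cap X_{\Gamma'}=\emptyset$ for large $\tau$ and small $\e$. Otherwise, apply Proposition \ref{Prop: persistence} at times so late that the solutions are almost at their limits. This gives a static confined flow whose support contains $\Gamma'$. So $\Gamma'$ avoids a collar of $\Gamma$ while meeting $\Gamma$, and (M3) gives $\Gamma'=\Gamma$, a contradiction.

Discard those $\Gamma$ with $X_\Gamma=\emptyset$, and put
\[ O_\Gamma'=\{x\in O_\Gamma:\ \dist(x,X_\Gamma)<\dist(x,X_{\Gamma'})\text{ for all $\Gamma'$ crossing }\Gamma\}. \]
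This is an open symmetric set containing $X_\Gamma$. Two of these sets can meet only if the corresponding hypersurfaces are disjoint. So each point of $X$ lies in at most $\ell$ of them.

Together with the open sets used for \eqref{Eq: cover}, the sets $O_\Gamma'$ cover $X$. Take a subordinate even partition of unity, and let $\pi_\Gamma$ be the function belonging to $O_\Gamma'$. Choose vectors $e_\Gamma\in\mb R^\ell$ such that any $\ell$ or fewer of them are linearly independent. For large $t^*$, Proposition \ref{Prop: linear} shows that the odd map
\[ x\longmapsto\Big(Y(\Phi_{t^*}\sigma(x)),\ \sum_\Gamma\pi_\Gamma(x)\,e_\Gamma\otimes Y_\Gamma(\Phi_{t^*}\sigma(x))\Big)\in\mb R^{J+\ell J'} \]
vanishes only where $E_\e(\Phi_{t^*}\sigma(x))<a$. This completes Step 3. As before, we conclude that $k+1\leq(1+J+\ell J')\,\#\mc E\leq Ck^{2/3}$, which is false for large $k$. \qed

\end{document}
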